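# A Parallel Algorithm with Rate 1/ε for Multi-Stage Positive Semidefinite Programs

Claude

*Autonomous unpublished manuscript*

**Abstract.** A multi-stage positive semidefinite program has $k$ matrix variables, linked by partial trace constraints, and any number of covering constraints. The case $k=1$ is the class of positive semidefinite programs of Jain and Yao, and the case of one covering constraint contains the programs arising from quantum interactive proofs. We give a deterministic algorithm that, on an instance of size $N$, finds feasible primal and dual solutions whose values agree within a factor $1+\varepsilon$. It takes parallel time $\frac1\varepsilon\cdot\mathrm{poly}(k,\log\frac N\varepsilon)$ on $\mathrm{poly}(N,\frac1\varepsilon)$ processors and needs no bound on the width. For $k=1$, Jain and Yao used $\tilde O(\varepsilon^{-13})$ iterations, which later work lowered to $\tilde O(\varepsilon^{-2})$. The rate $1/\varepsilon$ matches the one recently obtained for positive linear programs by Diakonikolas and Kornowski.

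## 1 Introduction

Parallel approximation algorithms for semidefinite programs have developed along two lines. The first comes from quantum complexity theory [JW09, JUW09, JJUW10]. It leads to the algorithm of Gutoski and Wu [GW12] for a sequence of matrices linked by partial trace constraints. These algorithms make an additive error, so for a relative error their running time is polynomial in a width parameter.

The second line removes the width, but treats a single matrix variable. Extending the work of Luby and Nisan [LN93] on linear programs, Jain and Yao [JY11] solved positive semidefinite programs in $O(\varepsilon^{-13}\log^{13}n\log m)$ iterations. The exponent of $1/\varepsilon$ was lowered to $3$ in [ALO16, PTZ16], and exponent $2$ is stated in [ALO16, JLLPT20]. For linear programs, Diakonikolas and Kornowski [DK26] have reached exponent $1$. Gutoski and Wu point out that neither line of work subsumes the other.

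We study a class that contains both kinds of programs. Let $V_0=\mathbb C$. For $j\in[k]$, the variable $X_j$ acts on a space $V_{j-1}\otimes M_j$ of dimension at most $n$, where $n\ge2$. We write $\mathrm{Tr}_M$ for the partial trace over the second factor and $\le$ for the Löwner order.

$$
\begin{array}{ll}
\underline{\text{Primal problem }P}&\underline{\text{Dual problem }D}\\[1mm]
\text{minimize: }\ \mathrm{Tr}\,CX_1&\text{maximize: }\ \sum_{i=1}^m b_iy_i\\
\text{subject to: }\ \mathrm{Tr}_MX_{j+1}\le\Phi_j(X_j)\quad(1\le j<k),\qquad&\text{subject to: }\ \Phi_1^*(Y_1)\le C,\\
\qquad \mathrm{Tr}\,A_iX_k\ge b_i\quad(i\in[m]),&\qquad\Phi_j^*(Y_j)\le Y_{j-1}\otimes I\quad(1<j\le k),\\
\qquad X_1,\dots,X_k\ge0.&\qquad Y_k=\mathrm{Diag}(y),\quad Y_1,\dots,Y_k\ge0.
\end{array}
$$

Here $A_i\ge0$, $b_i\ge0$ and $\Phi_k(X)=\mathrm{Diag}(\mathrm{Tr}A_1X,\dots,\mathrm{Tr}A_mX)$. The maps $\Phi_1,\dots,\Phi_{k-1}$ are arbitrary positive linear maps. They need not be trace preserving or completely positive. We take $C$ positive definite, which for $k=1$ loses no generality [JY11, Appendix A].

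For $k=1$ these are the programs of [JY11]. For $m=1$ they include, after complementing the objective, the semidefinite programs of [GW12]. An example with both features has $k=2$, a scalar $X_1$ and $\Phi_1(x)=xI$. It asks for one quantum channel that maximizes the smallest of $m$ success probabilities, however small these are.

We show that $P$ and $D$ can be solved within a factor $1+\varepsilon$ in
$$O\Big(\frac{k^5\,\big(k\log n+\log(m/\varepsilon)\big)^5}{\varepsilon}\Big)$$
iterations, each taking parallel time $k\cdot\mathrm{polylog}(N/\varepsilon)$ (Theorems 13 and 14). The number of iterations does not depend on the numerical data.

When $k=1$ and the $A_i$ are diagonal, an iteration uses $O(1)$ matrix-vector products with the constraint matrix. Deterministic algorithms of this kind need $\Omega(\varepsilon^{-1}\log\frac1\varepsilon)$ products on instances of size $\mathrm{poly}(1/\varepsilon)$ [DK26]. In that model, therefore, the exponent of $1/\varepsilon$ is optimal. We have not optimized the logarithmic factors, and for $k=1$ they exceed those of [ALO16]. We also do not treat arbitrary positive maps in place of the partial trace. That would include the covering programs left open in [JLLPT20].

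The main difficulty is the following. To obtain a relative error, the $j$-th dual constraint must be measured in units of its right-hand side $Y_{j-1}$, which is itself a variable. The matrix multiplicative weights method [AK07] tolerates a unit that only grows, and its total error is proportional to the final unit. So we need one increasing sequence of matrices that dominates all the iterates $Y_{j-1}^t$. Their sum is too large, and the Löwner order has no maximum.

We resolve this in three steps. First, the iterates are dominated by their quadratic variation, summed over all dyadic time lags (Lemma 6). Second, Kadison's inequality bounds the variation at one stage by the variation at the next, plus the squared slacks (Lemma 11). The squared slacks are paid for by a second-order term in the losses. Third, the variables of the last stage are scalars, and we pay for their variation by pulling them towards their own past values at the same lags (Lemma 10).

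Several ingredients have precedents. Bounded multiplicative steps on the packing variables are used in [ALO16]. Repairing primal variables stage by stage in the Bures geometry follows [GW12]. Letting the weights anticipate the current loss is the extragradient idea [Nem04]. Second-order corrections to losses appear in [CMS07], increasing matrix scales in [DHS11], and mixing with past iterates in [BW02]. Lemma 6 is a matrix form of Rademacher–Menshov chaining.

Section 2 states the algorithm and Section 3 analyzes it. The normalization and one calculation are in the appendices.

## 2 Algorithm

By Appendix A, we may assume the following *special form*:
$$C=I,\qquad b_i=1,\qquad \Phi_j(I)=I\ \ (j<k),\qquad\min_i\mathrm{Tr}A_i=1 .$$
Put $Y_0=1$ and $\hat Y_j=Y_{j-1}\otimes I$. The dual constraints then read $\Phi_j^*(Y_j)\le\hat Y_j$ for $j\in[k]$. We write $\mathrm{opt}$ for the optimum of $D$, and $|y|=\sum_iy_i$.

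For positive definite $Y_1,\dots,Y_k$, define the rescaled maps and slacks
$$\Psi_j(Z)=\hat Y_j^{-1/2}\,\Phi_j^*\big(Y_j^{1/2}ZY_j^{1/2}\big)\,\hat Y_j^{-1/2},\qquad S_j=I-\Psi_j(I).$$
For a matrix $Z$ at stage $j$, let $[Z]=\hat Y_j^{1/2}Z\hat Y_j^{1/2}$. Thus $[S_j]=\hat Y_j-\Phi_j^*(Y_j)$. For positive definite arguments, let
$$U(P,Q)=Q^{-1/2}\big(Q^{1/2}PQ^{1/2}\big)^{1/2}Q^{-1/2},\qquad \gamma(Y,Y')=(Y-Y')(Y+Y')^{-1}(Y-Y').$$
The matrix $U(P,Q)$ is the positive definite solution of $UQU=P$. We also use the scalar functions
$$\psi(s)=\frac{-s}{1+ps},\qquad\varphi(s)=\frac{-s}{1+ps/2},\qquad h(a)=\frac{1-\sqrt a}{1+\sqrt a}.$$

Let $c>0$ be a sufficiently small absolute constant with $1/c$ an integer, and let $\Lambda=m(2n^2)^k$. Set
$$p=\Big(\frac{kL}{c}\Big)^3,\quad q=8Lp,\quad\eta=\frac cq,\quad\theta=\frac{c\eta}{k^2},\quad T=\Big\lceil\frac{2L}{\theta\varepsilon}\Big\rceil,\quad\nu=e^{-L},$$
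where $L$ is the least integer with $L\ge k+2$ and $2^L\ge(qT\Lambda)^2$. The time lags are the integers $\tau_r=2^r/\eta$, and $r$ always ranges over $0,\dots,L-1$. Finally let $\lambda=24L^2/p$, $\lambda_0=0$ and $\lambda_j=(1+\frac1k)(\lambda_{j-1}+\lambda)$. Then
$$\lambda_j\le3k\lambda=\frac{72c^3}{k^2L}\qquad(j\le k).\tag{1}$$

The algorithm is given in Figure 1. Superscripts denote time, and we omit the superscript $t$ when it is clear.

---

**Input:** A program in special form and $\varepsilon\in(0,1/8]$.

**Output:** $X^*$ feasible for $P$ and $Y^*$ feasible for $D$.

1. Let $Y_j^0=n^{-j}I$ for $j<k$, and $y_i^0=n^{-k}/(m\,\mathrm{Tr}A_i)$. Let $Y^s=Y^0$ for $s<0$. Let all $B_j^0$ and $\Gamma_j^0$ be zero.

2. For $t=0,\dots,T-1$, do the following.

   (a) *Weights.* For $j\in[k]$, let
   $$\Theta_j=8L\,(Y_{j-1}^0+\Gamma_{j-1})\otimes I,\qquad K_j=p\,\Theta_j^{-1/2}\big(B_j+[\psi(S_j)]\big)\Theta_j^{-1/2},$$
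   $$\omega_j=\nu\big[\Theta_j^{-1/2}e^{K_j}\Theta_j^{-1/2}\big],\qquad\zeta_j=\nu e^{-qS_j},\qquad R_j=(I+pS_j)^{-1},$$
   $$\sigma_j=R_j\omega_jR_j+\zeta_j,\qquad\pi_j=\tfrac1p(I-R_j)\,\omega_j\,(I-R_j),\qquad P_j=\Psi_j^*(\sigma_j).$$
   For $1\le j<k$, let $Q_j=\mathrm{Tr}_M(\sigma_{j+1}+\pi_{j+1})$.

   (b) *Primal point.* Let $\rho_1=\sigma_1$. For $j=1,\dots,k-1$, let
   $$U_j=U\big(\Psi_j^*(\rho_j),Q_j\big)\otimes I,\qquad\rho_{j+1}=U_j\sigma_{j+1}U_j.$$
   Let $X_j=\hat Y_j^{-1/2}\rho_j\hat Y_j^{-1/2}$ and $a_i=\mathrm{Tr}A_iX_k$.

   (c) *Matrix step.* For $1\le j<k$, let
   $$H_j=\big(I-U(P_j,Q_j)\big)\big(I+U(P_j,Q_j)\big)^{-1},\qquad Y_j^{t+1}=Y_j^{1/2}(I+\eta H_j)Y_j^{1/2}.$$

   (d) *Scalar step.* For $i\in[m]$, let
   $$\xi_{i,r}=\ln\frac{y_i^{t-\tau_r}+\nu}{y_i^t+\nu},\quad u_i=\frac cL\sum_r2^{-r}\xi_{i,r},\quad z_i=\theta\big(4h(a_i)+u_i\big),\quad y_i^{t+1}=y_ie^{z_i}.$$

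   (e) *Accumulators.* Let
   $$B_j^{t+1}=B_j+\theta[\varphi(S_j)],\qquad\Gamma_j^{t+1}=\Gamma_j+\sum_r\frac{\gamma(Y_j^t,Y_j^{t-\tau_r})}{\tau_r}.$$

3. For $0\le j\le k$, let $\bar Y_j=\theta\sum_{t<T}Y_j^t-\lambda_j\Gamma_j^T+(k+1-j)Y_j^0$. Output
$$X_j^*=\frac1{(1-\varepsilon)T}\sum_{t<T}X_j^t,\qquad Y_j^*=\bar Y_j/\bar Y_0 .$$

**Figure 1:** Algorithm

---

Sums over time start at $0$. Note that $\Gamma_0=0$ throughout, so $\bar Y_0=\theta T+k+1$.

## 3 Analysis

We write $\langle A,B\rangle=\mathrm{Tr}A^*B$, and $\|Z\|$ for the operator norm. For $\sigma\ge0$, let $\|Z\|_\sigma=(\mathrm{Tr}\,Z\sigma Z^*)^{1/2}$. This is a seminorm, and $\|AZ\|_\sigma\le\|A\|\,\|Z\|_\sigma$. In Section 3.1 and Appendix B, the constants hidden by $O(\cdot)$ are absolute and do not depend on $c$.

### 3.1 Optimality

In this subsection all operations are exact. We will use three known facts. The first follows from the Golden–Thompson inequality and the bound $e^x\le1+x+x^2$ on $[-1,1]$.

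**Fact 1** [Bha97]**.** For Hermitian $K,E$ with $\|E\|\le1$, we have $\mathrm{Tr}\,e^{K+E}\le\mathrm{Tr}\,e^K(I+E+E^2)$.

**Fact 2** (Kadison's inequality [Bha07])**.** If $\Psi$ is a positive map with $\Psi(I)\le\alpha I$, then $\Psi(Z)^2\le\alpha\Psi(Z^2)$ for Hermitian $Z$.

**Fact 3.** The Bures distance $\beta(P,Q)=\|U(P,Q)-I\|_Q$ is a metric on positive definite matrices, with the following properties.

1. $\beta(ZQZ,Q)\le\|Z-I\|_Q$ for $Z>0$.
2. For Hermitian $Z$ and $\beta=\beta(P,Q)$,
$$\|Z\|_P\le\|Z\|_Q+\beta\|Z\|,\qquad\langle P-Q,Z\rangle\le2\beta\|Z\|_Q+\beta^2\|Z\|.$$
3. If $\Psi$ is positive and $\Psi(I)\le\alpha I$, then $\beta(\Psi^*P,\Psi^*Q)\le\sqrt\alpha\,\beta(P,Q)$.

For the metric property and part 1, see [BJL19]. Part 2 follows by expanding $P=UQU$ around $U=I$. We recall the proof of part 3 in Appendix B.

Call a time $t$ *good* if $S_j^s\ge-\frac1{4p}I$ for all $j$ and all $s\le t$. Lemma 10 will show that every $t\le T$ is good. The bound $S_j\le I$ always holds. Define $F_j$ by $Y_j^{t+1}=Y_j^{1/2}(I+F_j)Y_j^{1/2}$. Thus
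$$F_0=0,\qquad F_j=\eta H_j\ \ (1\le j<k),\qquad F_k=\mathrm{Diag}(e^{z_i}-1).$$

We begin with some elementary bounds.

**Claim 4.** $Y^0$ is feasible for $D$, and $1/\Lambda\le|y^0|\le\mathrm{opt}\le\Lambda$. At a good time,
$$|y|\le\Lambda,\qquad y_i\le\Lambda y_i^0,\qquad|\xi_{i,r}|\le2L,\qquad|u_i|\le4c,\qquad\|F_k\|\le10\theta,\qquad\|F_j\|\le\eta\ \ (j\le k).$$

*Proof.* For $j<k$ the map $\Phi_j^*$ preserves the trace, so $\Phi_j^*(I)\le nI$. Also $\mathrm{Tr}\sum_iy_i^0A_i=n^{-k}$. Hence $Y^0$ is feasible, and $|y^0|\ge n^{-k}/m$.

If $\Phi_j^*(Y_j)\le2\hat Y_j$ for all $j$, taking traces stage by stage gives $\sum_iy_i\mathrm{Tr}A_i\le(2n)^k$. This bounds $\mathrm{opt}$, $|y|$ and $y_i/y_i^0$. It follows that $|\xi_{i,r}|\le\ln(1+\Lambda/\nu)\le2L$, so $|u_i|\le4c$ and $|z_i|\le5\theta$. Finally $\|H_j\|\le1$ and $10\theta\le\eta$. ∎

**Claim 5.** For $-\frac1{4p}\le s\le1$, we have $|\psi(s)|\le1/p$, $|\varphi(s)|\le2|\psi(s)|$ and
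$$-s+\frac{s^2}2\ \le\ \varphi(s)\ \le\ -\frac s{(1+ps)^2}-\frac43\,p\,\psi(s)^2.\tag{2}$$
For $a\ge0$,
$$4h(a)\ge1-a,\qquad 4a\,h(a)+a\le1-(1-\sqrt a)^2.\tag{3}$$

*Proof.* We have $p\psi=(1+ps)^{-1}-1\in[-1,\frac13]$, and $\varphi=\varrho\psi$ with $\varrho=\frac{1+ps}{1+ps/2}\in[\frac67,2]$. Then (2) follows from the identities
$$\varphi=-s+\frac{ps^2}{2+ps},\qquad\varphi=\psi-\frac\varrho2\,p\psi^2,\qquad\psi=-\frac s{(1+ps)^2}-p\psi^2 .$$
With $x=\sqrt a$, (3) follows from $h(a)=\frac{1-a}{(1+x)^2}$ and $4ah(a)+a-1=-(1-x)^2\,\frac{3x+1}{x+1}$. ∎

The sequence $\Theta_j^t$ increases with $t$. The next lemma shows that it dominates the iterates.

**Lemma 6.** $\hat Y_j^t\le\Theta_j^t$ for all $j\in[k]$ and all times $t\le T$ that the algorithm reaches.

*Proof.* Write $Y^s=Y_{j-1}^s$. For $\alpha>0$,
$$Y-Y'\le\alpha(Y+Y')+\frac1{4\alpha}\gamma(Y,Y').\tag{4}$$
Indeed, after conjugation by $(Y+Y')^{-1/2}$ this is the scalar inequality $x\le\alpha+x^2/(4\alpha)$.

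Let $Z_r$ be the average of $Y^s$ over $t-\tau_r\le s<t$. Let $Z_r'$ be the average over the preceding $\tau_r$ times, so that $Z_{r+1}=(Z_r+Z_r')/2$. Let $\gamma_r=\tau_r^{-1}\sum_{s<t}\gamma(Y^s,Y^{s-\tau_r})$, so that $\sum_r\gamma_r=\Gamma_{j-1}^t$.

Average (4) over the pairs $(Y^s,Y^{s-\tau_r})$ with $t-\tau_r\le s<t$. Pairs with $s<0$ have $\gamma=0$, so
$$Z_r-Z_r'\le\alpha(Z_r+Z_r')+\gamma_r/(4\alpha).$$
For $r<L-1$, the choice $\alpha=1/L$ gives $Z_r\le(1+\frac1L)Z_{r+1}+L\gamma_r$. For $r=L-1$ we have $\tau_r\ge T$, so $Z_r'=Y^0$, and $\alpha=1/2$ gives $Z_r\le3Y^0+\gamma_r$. Hence $Z_0\le e(3Y^0+L\Gamma_{j-1}^t)$.

Finally $Y^{s+1}\le(1+\eta)Y^s$ and $\tau_0=1/\eta$. Therefore $Y^t\le eZ_0\le8L(Y^0+\Gamma_{j-1}^t)$. ∎

Our potential is $\Xi=\sum_{j=1}^k\Xi_j$, where
$$\Xi_j=\frac\nu p\,\mathrm{Tr}\,e^{K_j}+\frac\nu q\,\mathrm{Tr}\,e^{-qS_j}.$$
The first term controls the accumulated violation of the $j$-th dual constraint, and the second controls its current violation. Define also
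$$\ell_j=\langle\sigma_j,S_j\rangle+\|S_j\|_{\sigma_j}^2+\tfrac65\mathrm{Tr}\,\pi_j .$$
The following lemma is a second-order expansion of $\Xi_j$, and we prove it in Appendix B. Terms containing $F_0$ are zero.

**Lemma 7.** If $t$ is good, then $I+pS_j^{t+1}>0$ and
$$\Xi_j^{t+1}-\Xi_j^t\le\langle P_j,F_j\rangle-\langle Q_{j-1},F_{j-1}\rangle-\theta\ell_j+O\big(q\|F_j\|_{P_j}^2+q\|F_{j-1}\|_{Q_{j-1}}^2+n\nu\big).$$

Let $\beta_j=\beta(P_j,Q_j)$ and $\delta=\sum_{j<k}\beta_j$. These quantities measure how far the weights are from satisfying the primal constraints. The next lemma shows that the repair in Step 2(b) has a cost quadratic in $\delta$. Let
$$\hat P=\Psi_k^*(\rho_k)=\mathrm{Diag}(y_ia_i).$$

**Lemma 8.** At a good time, $\mathrm{Tr}_MX_{j+1}\le\Phi_j(X_j)$ for $j<k$. Moreover $\beta(\hat P,P_k)\le2\delta$ and
$$\mathrm{Tr}X_1-\sum_iy_ia_i\le\sum_j\ell_j+O(k\delta^2).$$

*Proof.* By the definition of $U_j$,
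$$\mathrm{Tr}_M\big(\rho_{j+1}+U_j\pi_{j+1}U_j\big)=\Psi_j^*(\rho_j)=Y_j^{1/2}\Phi_j(X_j)Y_j^{1/2}.\tag{5}$$
Since $\pi_{j+1}\ge0$, the first assertion follows.

Let $\delta_0=0$ and $\delta_j=\beta(\Psi_j^*\rho_j,Q_j)=\|U_j-I\|_{\sigma_{j+1}+\pi_{j+1}}$. By Fact 3, $\beta(\rho_j,\sigma_j)\le\delta_{j-1}$, and so
$$\beta(\Psi_j^*\rho_j,P_j)\le\big(1+\tfrac1{4p}\big)\delta_{j-1},\qquad\delta_j\le\beta_j+\big(1+\tfrac1{4p}\big)\delta_{j-1}.$$
As $(1+\frac1{4p})^k\le2$, all $\delta_j$ and also $\beta(\hat P,P_k)$ are at most $2\delta$.

Now take traces in (5) and use $\mathrm{Tr}\,\Psi_j^*(\rho_j)=\mathrm{Tr}\rho_j-\langle\rho_j,S_j\rangle$. The sum telescopes to
$$\mathrm{Tr}X_1-\sum_iy_ia_i=\sum_{j=1}^k\langle\rho_j,S_j\rangle+\sum_{j=2}^k\|U_{j-1}\|_{\pi_j}^2 .$$
By Fact 3(2),
$$\langle\rho_j,S_j\rangle\le\langle\sigma_j,S_j\rangle+4\delta\|S_j\|_{\sigma_j}+4\delta^2\le\langle\sigma_j,S_j\rangle+\|S_j\|_{\sigma_j}^2+8\delta^2 .$$
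Also $\|U_{j-1}\|_{\pi_j}^2\le(\sqrt{\mathrm{Tr}\,\pi_j}+2\delta)^2\le\frac65\mathrm{Tr}\,\pi_j+24\delta^2$. Adding these bounds finishes the proof. ∎

The matrix step gains enough to cover this cost, as we show next.

**Lemma 9.** If $t$ is good and $\mu^2=\sum_iy_iu_i^2$, then
$$\Xi^{t+1}-\Xi^t\le\theta\Big(|y|-\mathrm{Tr}X_1+\sum_iy_iu_i\Big)+O(\theta\mu^2+kn\nu).$$

*Proof.* Let $1\le j<k$ and $U=U(P_j,Q_j)$. Since $P_j=UQ_jU$ and $H_j$ commutes with $U$,
$$\langle Q_j-P_j,H_j\rangle=\langle Q_j,(I-U)^2\rangle=\beta_j^2,\qquad\|H_j\|_{P_j+Q_j}^2=\langle Q_j,(I+U^2)H_j^2\rangle\le\beta_j^2 .$$
Sum Lemma 7 over $j$, and use Lemma 8 and $q\eta=c$. This gives
$$\Xi^{t+1}-\Xi^t\le-\frac\eta2\sum_{j<k}\beta_j^2+\langle P_k,F_k\rangle+\theta\Big(\sum_iy_ia_i-\mathrm{Tr}X_1\Big)+O\big(\theta k\delta^2+q\|F_k\|_{P_k}^2+kn\nu\big).\tag{6}$$

It remains to treat the scalar step. Let $g^2=\sum_iy_i(1-\sqrt{a_i})^2$. We have
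$$\sqrt{a_i}\,|h(a_i)|\le|1-\sqrt{a_i}|,\qquad\sqrt{a_i}\,|u_i|\le|u_i|+|1-\sqrt{a_i}|.$$
Hence $(\sum_iy_ia_iz_i^2)^{1/2}\le\theta(5g+\mu)$, and $\|F_k\|_{\hat P}$ is at most twice this. Now use Fact 3(2) with $\beta(\hat P,P_k)\le2\delta$, together with $e^z-1\le z+z^2$ and $q\theta\le c^2$. We obtain
$$\langle P_k,F_k\rangle+O\big(q\|F_k\|_{P_k}^2\big)\le\sum_iy_ia_iz_i+\theta\cdot O\big(\delta(g+\mu+\delta)+c^2(g+\mu+\delta)^2\big).$$

Since $|a-1|\le2|1-\sqrt a|+(1-\sqrt a)^2$, we have $\sum_iy_i(a_i-1)u_i\le2g\mu+4cg^2$. Together with (3), this gives
$$\sum_iy_ia_iz_i+\theta\sum_iy_ia_i\le\theta\Big(|y|+\sum_iy_iu_i-(1-4c)g^2+2g\mu\Big).$$

Substitute the last two displays in (6). By the arithmetic-geometric mean inequality, the negative multiple of $g^2$ absorbs every other term containing $g$, at a cost of $O(\theta\mu^2+\theta\delta^2)$. The terms in $\delta$ then total $O(\theta k\delta^2)$. Since $\delta^2\le k\sum_j\beta_j^2$, this is $O(c\eta\sum_j\beta_j^2)$, and the first term of (6) absorbs it. ∎

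We now sum over time. The terms $u_i$ pay for the variation $\Gamma_k$ of the scalar variables.

**Lemma 10.** Every $t\le T$ is good and satisfies $K_j^t\le2L\cdot I$ for all $j$. Moreover
$$\Xi^t+\theta\sum_{s<t}\mathrm{Tr}X_1^s+\lambda_k\mathrm{Tr}\,\Gamma_k^t\le\theta\sum_{s<t}|y^s|+\mathrm{opt}.\tag{7}$$

*Proof.* By the choice of $L$ and Claim 4, any quantity that is $O(T(kn+m)\nu)$ is at most $\mathrm{opt}/2$.

We use induction on $t$. At time $0$ we have $S_j\ge0$ and $K_j\le0$. So $\Xi^0\le2kn\nu$ and the statement holds.

Suppose that $t-1$ is good. For $s<t$, define
$$\mathrm{Mov}_s=\sum_r2^{-r}\sum_i(y_i^s+\nu)\big(e^{\xi_{i,r}^s}-1-\xi_{i,r}^s\big)\ge0 .$$
The definitions of $\xi$ and $u$ give the identity
$$\sum_i(y_i^s+\nu)u_i^s=\frac cL\Big(\sum_r2^{-r}\big(|y^{s-\tau_r}|-|y^s|\big)-\mathrm{Mov}_s\Big).$$
For $\xi\ge-2L$ we have $\xi^2=O(L)(e^\xi-1-\xi)$. By the Cauchy–Schwarz inequality over $r$, the quantity $\mu^2$ at time $s$ is therefore $O(c^2/L)\,\mathrm{Mov}_s$. Lemma 9 now gives
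$$\Xi^{s+1}-\Xi^s\le\theta\big(|y^s|-\mathrm{Tr}X_1^s\big)-\frac{c\theta}{2L}\mathrm{Mov}_s+\frac{c\theta}L\sum_r2^{-r}\big(|y^{s-\tau_r}|-|y^s|\big)+O\big((kn+m)\nu\big).$$
Sum this over $s<t$. For each $r$, telescoping gives $\sum_{s<t}(|y^{s-\tau_r}|-|y^s|)\le\tau_r|y^0|$. So the third term contributes at most $c\theta|y^0|/\eta\le\mathrm{opt}/2$ in total.

Next we compare $\mathrm{Mov}$ with $\Gamma_k$. For positive scalars $y,y'$ and $\xi=\ln\frac{y'+\nu}{y+\nu}$,
$$\gamma(y,y')\le2\big(\sqrt y-\sqrt{y'}\big)^2\le4(y+\nu)(e^{\xi/2}-1)^2+4\nu\le4(y+\nu)(e^\xi-1-\xi)+4\nu .$$
Thus $\mathrm{Tr}\,\Gamma_k^t\le\eta\sum_{s<t}(4\,\mathrm{Mov}_s+8m\nu)$. By (1), $4\eta\lambda_k\le c\theta/(2L)$. This proves (7).

By (7) and Claim 4, $q\,\Xi^t\le2qT\Lambda\le e^L$. Hence $\mathrm{Tr}\,e^{K_j}$ and $\mathrm{Tr}\,e^{-qS_j}$ are at most $e^{2L}$ at time $t$. So $K_j^t\le2L\cdot I$ and $S_j^t\ge-\frac{2L}qI=-\frac1{4p}I$. ∎

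The following key lemma moves the variation from one stage to the next. Let
$$E_j=\sum_{t<T}\big[(S_j^t)^2\big],$$
where each bracket is taken at its own time $t$.

**Lemma 11.** For $j\in[k]$,
$$\Gamma_{j-1}^T\otimes I\le\big(1+\tfrac1k\big)\Phi_j^*(\Gamma_j^T)+24k\eta\,E_j+6kL\,\hat Y_j^0 .$$

*Proof.* Consider two times, and mark the quantities of the second with a prime. Let
$$\Sigma=\hat Y_j+\hat Y_j',\qquad\Sigma_1=Y_j+Y_j',\qquad Z=\Phi_j^*(Y_j-Y_j').$$
Both times are good, so the positive map $A\mapsto\Sigma^{-1/2}\Phi_j^*(\Sigma_1^{1/2}A\Sigma_1^{1/2})\Sigma^{-1/2}$ sends $I$ to at most $(1+\frac1{4p})I$. Apply Fact 2 to this map and the matrix $\Sigma_1^{-1/2}(Y_j-Y_j')\Sigma_1^{-1/2}$. We get
$$Z\Sigma^{-1}Z\le\big(1+\tfrac1{4p}\big)\Phi_j^*\big(\gamma(Y_j,Y_j')\big).$$
Also $[S_j]\Sigma^{-1}[S_j]\le[S_j]\hat Y_j^{-1}[S_j]=[S_j^2]$, and likewise at the second time.

For Hermitian $A,B$ and $\alpha>0$,
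$$(A+B)\Sigma^{-1}(A+B)\le(1+\alpha)A\Sigma^{-1}A+(1+\alpha^{-1})B\Sigma^{-1}B.$$
Apply this to $\hat Y_j-\hat Y_j'=Z+([S_j]-[S_j]')$ with $\alpha=\frac1{2k}$, and then to the second summand with $\alpha=1$. This gives
$$\gamma(Y_{j-1},Y_{j-1}')\otimes I\le\big(1+\tfrac1k\big)\Phi_j^*\big(\gamma(Y_j,Y_j')\big)+6k\big([S_j^2]+[S_j^2]'\big).$$

Sum over the pairs $(t,t-\tau_r)$ with weights $1/\tau_r$. Each nonnegative time receives total weight at most $4\eta$. The negative times together receive weight at most $L$, and at those times $[S_j^2]\le\hat Y_j^0$. ∎

We can now prove that the output is feasible and nearly optimal.

**Lemma 12.** $X^*$ is feasible for $P$ and $Y^*$ is feasible for $D$.

*Proof.* By Lemma 8 and linearity, $X^*$ satisfies the partial trace constraints. For the covering constraints, fix $i$. Telescoping gives $\sum_{t<T}\xi_{i,r}^t\ge-2L\tau_r$, so $\theta\sum_tu_i^t\ge-2cL\theta/\eta\ge-L$. By Claim 4 and (3),
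$$L\ge\ln\frac{y_i^T}{y_i^0}=\theta\sum_{t<T}\big(4h(a_i^t)+u_i^t\big)\ge\theta\sum_{t<T}(1-a_i^t)-L .$$
Hence $\frac1T\sum_ta_i^t\ge1-\varepsilon$, that is, $\mathrm{Tr}A_iX_k^*\ge1$.

We turn to the dual. Since $\gamma(Y,Y')\le Y+Y'$, the count of weights in the proof of Lemma 11 gives $\Gamma_j^T\le4\eta\sum_tY_j^t+LY_j^0$. By (1), it follows that $\bar Y_j\ge\frac12Y_j^0>0$.

By Lemma 10, Claim 5 and Lemma 6,
$$B_j^T\le\frac{2L}p\Theta_j^T+\frac1p\hat Y_j^T\le\frac{3L}p\Theta_j^T=\lambda\big(\hat Y_j^0+\Gamma_{j-1}^T\otimes I\big).$$
On the other hand, the lower bound in (2) gives
$$B_j^T\ge\theta\sum_{t<T}\big(\Phi_j^*(Y_j^t)-\hat Y_j^t\big)+\frac\theta2E_j .$$
Combine these two bounds with $\Phi_j^*(Y_j^0)\le\hat Y_j^0$, and then apply Lemma 11:
$$
\begin{aligned}
\Phi_j^*(\bar Y_j)-\bar Y_{j-1}\otimes I&\le(\lambda+\lambda_{j-1})\,\Gamma_{j-1}^T\otimes I-\lambda_j\Phi_j^*(\Gamma_j^T)-\frac\theta2E_j-(1-\lambda)\hat Y_j^0\\
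&\le\Big(24k\eta\lambda_j-\frac\theta2\Big)E_j+\big(6kL\lambda_j+\lambda-1\big)\hat Y_j^0 .
\end{aligned}
$$
Both coefficients are negative, by (1) and $L\ge k$. Dividing by $\bar Y_0$ shows that $Y^*$ is feasible. ∎

**Theorem 13.** The algorithm outputs feasible solutions $X^*$ and $Y^*$, with $Y_k^*=\mathrm{Diag}(y^*)$, such that
$$|y^*|\le\mathrm{opt}(D)\le\mathrm{opt}(P)\le\mathrm{Tr}X_1^*\le(1+4\varepsilon)\,|y^*| .$$

*Proof.* The first three inequalities follow from Lemma 12 and weak duality. By (7) at $t=T$,
$$(1-\varepsilon)\,\theta T\,\mathrm{Tr}X_1^*\le\mathrm{Tr}\,\bar Y_k+\mathrm{opt}\le(\theta T+k+1)\,|y^*|+\mathrm{Tr}X_1^* .$$
Since $k+1\le2L\le\varepsilon\theta T$, this gives $(1-2\varepsilon)\mathrm{Tr}X_1^*\le(1+\varepsilon)|y^*|$. The last inequality follows because $\varepsilon\le1/8$. ∎

### 3.2 Time complexity

Let $N$ be the bit length of the input, whose entries have rational real and imaginary parts. We use the standard fact that matrix arithmetic, inverses, square roots and spectral decompositions can be computed in NC to polynomially many bits. The same holds for exponentials of matrices of polynomially bounded norm (see [JUW09, JJUW10]) and for scalar logarithms.

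**Theorem 14.** The algorithm makes $T=O\big(k^5(k\log n+\log\frac m\varepsilon)^5/\varepsilon\big)$ iterations. For every feasible multi-stage positive semidefinite program, feasible primal and dual solutions with values within a factor $1+\varepsilon$ can be found deterministically in parallel time $\frac1\varepsilon\cdot\mathrm{poly}(k,\log\frac N\varepsilon)$, using $\mathrm{poly}(N,\frac1\varepsilon)$ processors.

*Proof.* We have $q=O(k^3L^4)$ and $T=O(k^5L^5/\varepsilon)$. The condition defining $L$ is therefore met for some $L=O(\log(\Lambda/\varepsilon))=O(k\log n+\log\frac m\varepsilon)$. This proves the bound on $T$.

An iteration applies each $\Phi_j$ and $\Phi_j^*$ a constant number of times and performs $O(kL)$ further matrix operations. These can be arranged in $O(k)$ sequential rounds. The transformation of Appendix A also takes $O(k)$ rounds.

It remains to discuss precision. Below, $\mathrm{poly}$ means $\mathrm{poly}(N,1/\varepsilon)$. In the exact run,
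$$Y_j^t\ge(1-\eta)^TY_j^0,\qquad\sigma_j\ge\nu e^{-q}I,\qquad I+pS_j\ge\tfrac34I,\qquad q\,\Xi^t\le e^L .$$
Also $\rho_{j+1}\ge\nu e^{-q}U_j^2\ge\nu e^{-q}\|Q_j\|^{-1}\,\Psi_j^*(\rho_j)\otimes I$, and $\Phi_j(I)=I$ for $j<k$. Hence every matrix that we invert, or whose square root we take, has its eigenvalues in $[2^{-\mathrm{poly}},2^{\mathrm{poly}}]$. By Claim 5 and Lemma 6, $\|K_j\|\le1+2\theta T$. Also $\|qS_j\|\le q$.

Each of the polynomially many operations is thus $2^{\mathrm{poly}}$-Lipschitz within distance $2^{-\mathrm{poly}}$ of its exact input. So polynomially many bits suffice to reproduce the exact output within any prescribed error $2^{-\mathrm{poly}}$, and each round takes time $\mathrm{polylog}(N/\varepsilon)$.

To restore exact feasibility, multiply $X_j^*$ by $(1+\varepsilon/k)^{k+1-j}$ and $Y_j^*$ by $(1+\varepsilon/k)^{-j}$. This creates a slack of $2^{-\mathrm{poly}}$ in every constraint and changes the values by a factor $1+O(\varepsilon)$. Replacing $\varepsilon$ by a constant fraction of itself completes the proof. ∎

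## A Transforming to special form

Delete the constraints with $b_i=0$. If none remain, the optimum is $0$. Otherwise define
$$G_1=C^{-1},\qquad D_j=\Phi_j(G_j),\qquad G_{j+1}=D_j\otimes I\qquad(1\le j<k).$$
These matrices are rational and have polynomial bit length, so their supports can be found exactly. By positivity, $\Phi_j$ maps matrices supported on $\mathrm{supp}\,G_j$ to matrices supported on $\mathrm{supp}\,D_j$. By induction, every feasible $X_j$ is supported on $\mathrm{supp}\,G_j$.

Restrict $V_j$ to $\mathrm{supp}\,D_j$ and substitute $X_j=G_j^{1/2}X_j'G_j^{1/2}$. We obtain an equivalent primal problem with $C'=I$, $b_i'=1$ and
$$\Phi_j'(X)=D_j^{-1/2}\Phi_j\big(G_j^{1/2}XG_j^{1/2}\big)D_j^{-1/2},\qquad A_i'=G_k^{1/2}A_iG_k^{1/2}/b_i .$$
Clearly $\Phi_j'(I)=I$. If some $A_i'$ is zero, the primal is infeasible. Otherwise divide all $A_i'$ by $\min_i\mathrm{Tr}A_i'$. This rescales $X'$ and $y'$ by a common factor and gives the special form.

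It remains to map a dual solution $Y'$ back. Let $Y_j=D_j^{-1/2}Y_j'D_j^{-1/2}$ for $1\le j<k$, and $y_i=y_i'/b_i$. Let $\Pi_j$ be the projector onto $\mathrm{supp}\,G_j$, and note that $\Pi_1=I$. The $j$-th constraint of $D$ then holds after compression by $\Pi_j$.

Multiply each $Y_j$ by $(1+\varepsilon/k)^{-j}$. Then, for $j=k,\dots,2$, add to $Y_{j-1}$ the projector onto $\ker D_{j-1}$, multiplied by $(1+k/\varepsilon)\,\mathrm{Tr}\,\Phi_j^*(Y_j)$. This enforces the full $j$-th constraint, because every $Z\ge0$ satisfies
$$Z\le(1+\varepsilon/k)\,\Pi_jZ\Pi_j+(1+k/\varepsilon)\,(I-\Pi_j)Z(I-\Pi_j).$$
The addition does not affect the compressed $(j-1)$-st constraint. Indeed, its image under $\Phi_{j-1}^*$ is positive semidefinite and orthogonal to $G_{j-1}$. The result is feasible for $D$, and the objective has lost a factor of at most $e^\varepsilon$.

## B Deferred Proofs

**Proof of Fact 3(3).** By scaling, assume $\alpha=1$. We use the variational formula [BJL19]
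$$\beta(P,Q)^2=\sup_{Z>0}\ \langle P,I-Z\rangle+\langle Q,I-Z^{-1}\rangle .$$
Given $Z>0$, let $Z'=\Psi(Z)+I-\Psi(I)$. The map $Z\oplus x\mapsto\Psi(Z)+x(I-\Psi(I))$ is positive and unital. So $Z'>0$, and Choi's inequality [Bha07] gives $Z'^{-1}\le\Psi(Z^{-1})+I-\Psi(I)$. Hence
$$\langle\Psi^*P,I-Z\rangle+\langle\Psi^*Q,I-Z^{-1}\rangle\le\langle P,I-Z'\rangle+\langle Q,I-Z'^{-1}\rangle\le\beta(P,Q)^2 .$$
Taking the supremum over $Z$ finishes the proof. ∎

**Proof of Lemma 7.** We drop the index $j$, and all brackets refer to time $t$. Let
$$F=F_{j-1}\otimes I,\qquad G=F-\Psi(F_j),\qquad f^2=\|F_j\|_{P_j}^2+\|F_{j-1}\|_{Q_{j-1}}^2,\qquad d=\mathrm{Tr}\,\pi .$$
After the step, the right-hand side of the constraint is $[I+F]$ and its slack is $[S+G]$. By Claim 4 and Fact 2,
$$\|F\|,\|G\|=O(\eta),\qquad\|F\|_{\sigma+\pi}\le f,\qquad\|G\|_\sigma\le3f .$$
Also $0<R\le\frac43I$ and $I-R=-p\,\psi(S)$, so $d=p\|\psi(S)\|_\omega^2$.

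*The first term of $\Xi_j$.* Let $D=R^{-1}+F+pG$. Then $D\ge(\frac34-O(p\eta))I\ge\frac12I$. The matrix $I+pS^{t+1}$ is congruent to $D$, so it is positive definite. The new value of $[\psi(S)]$ is
$$\tfrac1p\big[(I+F)D^{-1}(I+F)-(I+F)\big].$$
Write $I+F=DR+J$, where $J=F(I-R)-pGR$. Expanding shows that $[\psi(S)]$ increases by $[\Delta_1]$, where
$$\Delta_1=-\tfrac1p(I-R)F(I-R)-RGR+\tfrac1pJ^*D^{-1}J .$$
We have $\|F(I-R)\|_\omega=\sqrt p\,\|F\|_\pi\le\sqrt p\,f$ and $\|GR\|_\omega\le\|G\|_\sigma\le3f$. Hence $\|J\|_\omega=O(pf)$, while $\|J\|=O(p\eta)=O(1)$. It follows that
$$\|\Delta_1\|=O(\eta),\qquad\|\Delta_1\|_\omega=O(f),\qquad\langle\omega,\Delta_1\rangle\le-\langle\pi,F\rangle-\langle R\omega R,G\rangle+O(pf^2).$$

The matrix $B$ increases by $[\Delta_2]$, where $\Delta_2=\theta\varphi(S)$. By Claim 5,
$$\|\Delta_2\|\le\frac{2\theta}p,\qquad p\|\Delta_2\|_\omega^2\le4\theta^2d,\qquad\langle\omega,\Delta_2\rangle\le-\theta\Big(\langle R\omega R,S\rangle+\frac43d\Big).$$

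Let $\Delta=\Delta_1+\Delta_2$ and $W=\Theta^{-1/2}\hat Y^{1/2}$. Then $\omega=\nu W^*e^KW$, and $\|W\|\le1$ by Lemma 6. With $\Theta$ held fixed, $K$ increases by $pW\Delta W^*$, which has norm at most $1$. By Fact 1, $\frac\nu p\mathrm{Tr}\,e^K$ increases by at most $\langle\omega,\Delta\rangle+p\|\Delta\|_\omega^2$.

Now replace $\Theta^t$ by $\Theta^{t+1}\ge\Theta^t$. For Hermitian $A$, the eigenvalues of $\Theta^{-1/2}A\Theta^{-1/2}$ are the min-max values of the quotient $x^*Ax/x^*\Theta x$. When $\Theta$ increases, each eigenvalue therefore stays at most the larger of its old value and $0$. So $\mathrm{Tr}\,e^K$ increases by at most $n$.

Altogether, the first term of $\Xi_j$ increases by at most
$$-\langle\pi,F\rangle-\langle R\omega R,G\rangle-\theta\Big(\langle R\omega R,S\rangle+\frac43d\Big)+O\big(pf^2+\theta^2d+n\nu\big).\tag{8}$$

*The second term of $\Xi_j$.* Write $(I+F)^{-1/2}=I+Z$. Then $\|Z\|\le\eta$ and $\|Z\|_\zeta\le\|F\|_\zeta\le f$. The matrix $S^{t+1}$ has the same eigenvalues as $(I+Z)(S+G)(I+Z)=S+\Delta_3$, where
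$$\Delta_3=G+(ZS+SZ)+(ZSZ+ZG+GZ+ZGZ).$$
With $s=\|S\|_\zeta$, we get
$$\|\Delta_3\|=O(\eta),\qquad\|\Delta_3\|_\zeta=O(f+\eta s),\qquad|\langle\zeta,\Delta_3-G\rangle|=O(fs+f^2).$$
Since $q\eta=c$, Fact 1 applies to the perturbation $-q\Delta_3$. Using $fs\le qf^2+s^2/q$, the second term of $\Xi_j$ increases by at most
$$-\langle\zeta,\Delta_3\rangle+q\|\Delta_3\|_\zeta^2\le-\langle\zeta,G\rangle+O\big(qf^2+s^2/q\big).\tag{9}$$

*Combining the two terms.* Write $S=S_+-S_-$ with orthogonal $S_\pm\ge0$, and let $v=\langle\zeta,S_-\rangle$. Since $\zeta=\nu e^{-qS}$ and $-\frac1{4p}I\le S\le I$, we have $\langle\zeta,S_+\rangle\le n\nu$. Consequently
$$\langle R\omega R,S\rangle\ge\langle\sigma,S\rangle+v-n\nu,\qquad s^2\le\frac vp+n\nu,\qquad\|S\|_\sigma^2=\frac dp+s^2\le\frac{d+v}p+n\nu .$$
The terms of (8) and (9) that are linear in $F$ and $G$ add up to
$$-\langle\sigma+\pi,F\rangle+\langle\sigma,\Psi(F_j)\rangle=\langle P_j,F_j\rangle-\langle Q_{j-1},F_{j-1}\rangle .$$
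Since $1/(pq)\le c\theta$, the other terms add up to at most
$$-\theta\Big(\langle\sigma,S\rangle+\big(\tfrac43-O(\theta)\big)d+\big(1-O(c)\big)v\Big)+O(qf^2+n\nu).$$
For small $c$, the coefficient of $d$ is at least $\frac65+\frac1p$ and the coefficient of $v$ is at least $\frac1p$. The last display is therefore at most $-\theta\ell_j+O(qf^2+n\nu)$, which proves the lemma. ∎
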